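\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\df}{d^{\dagger}}
\newcommand{\Cf}{\mathcal{C}^{\dagger}(S)}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tl}{tl}

\begin{document}

\title[Fully expansive conservative models]{Fully expansive conservative models for loxodromic surface homeomorphisms}
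\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homeomorphism of a closed orientable surface of positive genus, in any isotopy class, acts loxodromically on the fine curve graph if and only if it is monotonically semiconjugate to a continuum-wise fully expansive homeomorphism of the same surface. This factor is unique, has the periodic specification property, and can be made area preserving and Bernoulli. We deduce that every orientation-preserving loxodromic homeomorphism is pseudo-Anosov relative to one periodic orbit. We also construct an ergodic area-preserving homeomorphism of the torus, isotopic to the identity, whose rotation set has nonempty interior and whose periodic points are nowhere dense. This answers two questions of Garc\'ia-Sassi and Tal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

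\subsection{Motivation}
A surface homeomorphism may combine robust chaotic behaviour with sinks, islands and wandering regions. One would like to collapse the latter and keep the former, without changing the surface. Garc\'ia-Sassi and Tal \cite{GT24} achieved this for homeomorphisms of $\T^2$ isotopic to the identity whose rotation set has nonempty interior. They collapse every continuum whose iterates stay bounded in the universal covering. The resulting \emph{essential factor} has the same rotation set, is area preserving and topologically mixing, expands every nontrivial continuum, and has horseshoes in every open set.

This paper addresses three questions raised by that theorem. Exactly which homeomorphisms have such a model? How much hyperbolic behaviour does the model have? If the original map is already conservative and transitive, does it share the dense periodic points of its model?

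\subsection{Essential factors and the fine curve graph}
Throughout, $S$ is a closed connected orientable surface of genus at least one. Its fine curve graph $\Cf$, introduced by Bowden, Hensel and Webb \cite{BHW}, is a Gromov hyperbolic graph whose vertices are the non-contractible simple closed curves. A homeomorphism $f$ is \emph{loxodromic} if its asymptotic translation length $\tl(f)$ on $\Cf$ is positive.

A map that is isotopic to a pseudo-Anosov map relative to a finite invariant set is loxodromic \cite{BHW}. For maps isotopic to the identity the converse holds, by \cite{BHMMW} on the torus and by Guih\'eneuf and Militon \cite{GM} in higher genus. Both proofs go through rotation sets, and on the torus being loxodromic amounts to the hypothesis of \cite{GT24}. In an arbitrary isotopy class, Fanoni, Hensel and Le Roux \cite{FHL} compare $f$ with its mapping classes relative to finite invariant sets, assuming that periodic points are dense. They also show that cell-like extensions preserve translation length.

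The closest work to ours is the recent paper \cite{GT26}. Using the generalized foliations of \cite{Mil}, it extends the main theorem of \cite{GT24} to all maps that are pseudo-Anosov relative to a finite set. When $f$ is moreover a $\mathcal C^\infty$ diffeomorphism, Crovisier, Garc\'ia-Sassi, Lima and Tal \cite{CGLT} prove that the factor has a unique measure of maximal entropy, which is Bernoulli and fully supported.

\subsection{Statement of results}
A continuous surjection is \emph{monotone} if its fibres are connected. A continuum $\wt K$ in the universal covering $\wt S$ is \emph{dynamically bounded} for $f$ if $\sup_{n\in\Z}\diam\wt f^n(\wt K)<\infty$, where $\wt f$ is any lift.

\begin{definition}[\textbf{Full expansiveness}, \cite{Kato2}]
A homeomorphism $g$ of $S$ is \emph{(continuum-wise) fully expansive} if for all $\eps,\delta>0$ there is $N$ such that every continuum $K$ with $\diam K\geq\delta$ satisfies one of the following: $g^n(K)$ is $\eps$-dense for all $n\geq N$, or $g^{-n}(K)$ is $\eps$-dense for all $n\geq N$.
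\end{definition}

\begin{mainthm}\label{thmA}
For a homeomorphism $f$ of $S$, the following are equivalent.
\begin{enumerate}
\item $f$ is loxodromic.
\item $f$ is monotonically semiconjugate to a fully expansive homeomorphism of $S$.
\end{enumerate}
If $f$ preserves orientation, they are also equivalent to each of the following.
\begin{enumerate}
\setcounter{enumi}{2}
\item $f$ is isotopic to a pseudo-Anosov map relative to a finite invariant set.
\item $f$ is isotopic to a pseudo-Anosov map relative to a single periodic orbit.
\end{enumerate}
\end{mainthm}

To our knowledge, the equivalence of (1) and (2) is new in every isotopy class, and the implication from (1) to (3) is new for reducible classes in higher genus. Our proof runs in the opposite direction to \cite{GT26}. We build the factor from the action on $\Cf$ alone, with no periodic point given in advance, and obtain the pseudo-Anosov class at the end.

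\begin{definition}[\textbf{Periodic specification}]
A homeomorphism $g$ has the \emph{periodic specification property} if for each $\eps>0$ there is $N$ with the following property. Given points $x_1,\dots,x_r$, lengths $n_i\geq0$ and times $s_1<\dots<s_{r+1}=s_1+p$ with $s_{i+1}-s_i-n_i\geq N$, there is $y=g^p(y)$ such that $\dd(g^{s_i+j}(y),g^j(x_i))<\eps$ for $1\leq i\leq r$ and $0\leq j\leq n_i$.
\end{definition}

\begin{mainthm}\label{thmB}
Let $f$ be a loxodromic homeomorphism of $S$. There is a monotone semiconjugacy $h$, homotopic to the identity, from $f$ to a homeomorphism $g$ of $S$ with the following properties.
\begin{enumerate}
\item $g$ is fully expansive and isotopic to $f$, and $\tl(g)=\tl(f)$.
\item The fibres of $h$ are the projections of the maximal dynamically bounded continua. Every monotone semiconjugacy from $f$ to a fully expansive homeomorphism of $S$ has these same fibres.
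\item $g$ has the periodic specification property. In particular $\htop(g)>0$.
\item Let $\tau$ be an aperiodic ergodic automorphism of a standard probability space, with entropy less than $\htop(g)$. After a change of coordinates isotopic to the identity, $g$ preserves area and $(g,\mathrm{area})$ is isomorphic to $\tau$. In particular, $g$ can be made area preserving and Bernoulli.
\end{enumerate}
\end{mainthm}

By (2), $g$ is the factor of \cite{GT24,GT26} whenever those papers apply, so it has all the properties proved there. Item (3) strengthens topological mixing and density of periodic points. The invariant measures built in those papers are countable sums of measures carried by horseshoes, whereas item (4) gives ergodic ones and needs no smoothness. Its strict inequality cannot be relaxed, since a linear Anosov map has only one measure of maximal entropy.

\begin{maincor}\label{corC}
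Every rotation set with nonempty interior of a homeomorphism of $\T^2$ isotopic to the identity is also the rotation set of one that is area preserving, Bernoulli and fully expansive, and has the periodic specification property.
\end{maincor}

Our last result shows that the passage to the factor is necessary, even for ergodic conservative maps.

\begin{mainthm}\label{thmD}
Every isotopy class that contains a loxodromic homeomorphism contains one that is area preserving and ergodic, and whose periodic points all lie in a totally disconnected compact set. In particular, there is such a homeomorphism of $\T^2$, isotopic to the identity, whose rotation set has nonempty interior.
\end{mainthm}

Questions (4) and (5) of \cite{GT24} ask whether, for such a rotation set, periodic points are dense in the essential set of a nonwandering map, and in the whole torus for a transitive map. The map of Theorem \ref{thmD} is transitive, so both answers are negative.

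\subsection{Organization of the article}
Section \ref{sec:prelim} collects the tools we quote. In Section \ref{sec:heights} we introduce the main one, the \emph{heights} of a continuum. They record which part of the axis of $f$ can be reached by curves that avoid the continuum, and they replace the anchoring techniques of \cite{GT24}. In Section \ref{sec:factor} we build the factor and show that it is fully expansive. Section \ref{sec:spec} proves specification, and Section \ref{sec:converse} shows that fully expansive maps are loxodromic. Theorems \ref{thmA} and \ref{thmB} are assembled in Section \ref{sec:proofs}, and Theorem \ref{thmD} is proved in Section \ref{sec:example}.

\subsection{Some open questions}
\begin{enumerate}
\item Can the map in Theorem \ref{thmD} be a diffeomorphism? Our construction gives only a homeomorphism.
\item Is an orientation-reversing loxodromic homeomorphism pseudo-Anosov relative to a finite set? We prove this only for its square.
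\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
We give $S$ a flat or hyperbolic metric, with distance $\dd$. All small constants are taken less than a quarter of the injectivity radius. A \emph{curve} is a non-contractible simple closed curve, an \emph{arc} is an embedded compact interval, and \emph{polygonal} means piecewise geodesic. Limits of compact sets are Hausdorff limits.

A continuum $K\subset S$ is \emph{inessential} if it lies in an open disk, as every arc does. We then write $\|K\|$ for the diameter of a lift of $K$. The \emph{filling} of a continuum of $\wt S$ is its union with the bounded components of its complement. Filling preserves diameter and commutes with homeomorphisms of $\wt S$.

We use basic continuum theory, such as boundary bumping, as in \cite{Nadler}. We also use the \emph{crossing lemma}: a compact subset of a square that meets every arc joining two opposite sides contains a continuum joining the other two.

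The quotient of $S$ by an upper semicontinuous decomposition into inessential continua that lift to filled continua is homeomorphic to $S$ \cite{RS}. Every monotone surjection $h\colon S\to S$ is a uniform limit of homeomorphisms $h_i$ \cite{Youngs}. Hence $h$ is homotopic to the identity after composing it with a homeomorphism. It then has a monotone lift $\wt h$ at bounded distance from the identity. If $hf=gh$ for homeomorphisms $f$ and $g$, then
\begin{equation}\label{eq:conj}
h_i f h_i^{-1}\longrightarrow g\quad\text{uniformly.}
\end{equation}

\subsection{The fine curve graph}
Two curves are adjacent in $\Cf$ if they are disjoint or, when $S=\T^2$, if they meet in a single point where they cross. We write $\df$ for the distance and $\tl(f)=\lim\df(c,f^n(c))/n$. For a finite set $P$, the \emph{surviving curve graph} is defined in the same way, with curves in $S\setminus P$ taken up to isotopy relative to $P$. Its distance is $d_P$. A \emph{bicorn} of two transverse curves is a simple closed curve made of one arc of each.

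\begin{theorem}\label{thm:quoted}
\begin{enumerate}
\item $\Cf$ and the surviving curve graphs are hyperbolic, with a constant independent of $P$ \cite{BHW}.
\item For curves that miss $P$ we have $d_P\leq\df$. Equality holds if they are transverse and $P$ meets every complementary component of their union \cite[Lemma 3.4]{BHW}.
\item $\tl$ is continuous for the uniform topology \cite{BHMMW}.
\item There is $C_1$, independent of $P$, with the following property. If $\alpha,\beta$ are nonseparating and in minimal position in $S\setminus P$, every nonseparating bicorn $c$ of $\alpha$ and $\beta$ satisfies $d_P(\alpha,c)+d_P(c,\beta)\leq d_P(\alpha,\beta)+C_1$ \cite{Ras}.
\end{enumerate}
\end{theorem}

For (4), Rasmussen checks that nonseparating bicorns satisfy the criterion \cite[Proposition 3.1]{Bow} with universal constants. They are therefore uniformly close to geodesics of the nonseparating curve graph, which is uniformly quasi-isometric to the surviving one. Note that by (3) and \eqref{eq:conj}, a monotone semiconjugacy between homeomorphisms of $S$ preserves $\tl$.

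\begin{lemma}\label{lem:twoarcs}
There is $C_0$ with the following property. Suppose that a curve $c$ is the union of two polygonal arcs $a,b$ meeting only at their endpoints, and that $\alpha,\beta$ are curves with $\alpha\cap a=\beta\cap b=\varnothing$. Then
\[\df(\alpha,c)+\df(c,\beta)\leq\df(\alpha,\beta)+C_0.\]
\end{lemma}

\begin{proof}
Moving the curves a bounded distance in $\Cf$ affects only the constant. The component of $S\setminus\alpha$ containing $a$ contains a nonseparating curve, and within that component we can isotope this curve so that it contains $a$. The same holds for $\beta$ and $b$. So we may assume instead that $\alpha\supset a$ and $\beta\supset b$ are nonseparating, polygonal and transverse. Then $c$ is a bicorn.

Suppose that $c$ separates. Cut $\alpha$ at its intersections with $b$, and close each piece with a subarc of $b$. The homology classes of these bicorns add up to $[\alpha]\neq0$, so one of them is nonseparating. It lies in the closure of one side of $c$, so a parallel copy of it misses $c$. We use it in place of $c$.

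Let $c'$ be a parallel copy of $c$ transverse to $\alpha$ and $\beta$. Let $P$ consist of one point in each component of the complement of $\alpha\cup\beta\cup c'$. On the curves $\alpha,\beta,c'$ the distances $\df$ and $d_P$ agree, and $d_P(c,c')\leq1$. Theorem \ref{thm:quoted}(4) now gives the result.
\end{proof}

\subsection{Stable and unstable continua}
A homeomorphism $g$ is \emph{continuum-wise expansive}, with constant $e>0$, if every nontrivial continuum has an iterate of diameter greater than $e$. Fully expansive maps have this property. A continuum $K$ is \emph{stable} if $\diam g^n(K)\to0$ as $n\to+\infty$, and \emph{unstable} if it is stable for $g^{-1}$. The next lemma goes back to Kato \cite{Kato1}.

\begin{lemma}\label{lem:kato}
Let $g$ be continuum-wise expansive. There is $\delta_0\in(0,e)$ such that the following hold for every continuum $K$, and likewise for $g^{-1}$.
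\begin{enumerate}
\item If $n\geq0$ and both $K$ and $g^n(K)$ have diameter at most $\delta_0$, then $\diam g^j(K)\leq e$ for $0\leq j\leq n$.
\item If $\diam g^n(K)\leq e$ for all large $n$, then $K$ is stable.
\item If $K$ is both stable and unstable, then it is a point.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails for every $\delta_0$, there are $K_i$ and $n_i$ such that the diameters of $K_i$ and $g^{n_i}(K_i)$ tend to $0$ while $\max_{0\leq j\leq n_i}\diam g^j(K_i)>e$. Shrinking $K_i$ continuously towards a point, we make this maximum equal to $e$, attained at $j_i$. Both $j_i$ and $n_i-j_i$ tend to infinity. So a limit of $g^{j_i}(K_i)$ is nontrivial and all its iterates have diameter at most $e$, which is impossible. If (2) fails, a limit of forward iterates of $K$ gives the same contradiction. For (3), apply (1) in both time directions to a subcontinuum of diameter at most $\delta_0$.
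\end{proof}

Let $D$ be a closed disk of diameter at most $\delta_0$. Declare two points equivalent if some stable continuum in $D$ contains both. By Lemma \ref{lem:kato}, this is a closed equivalence relation whose classes are stable continua. We call them the \emph{stable plaques} of $D$. They are filled, because the filling of a stable continuum is stable. \emph{Unstable plaques} are defined in the same way.

\section{Heights of continua}\label{sec:heights}

In this section $f$ is loxodromic.

\subsection{Construction}
Fix a simple closed geodesic $\alpha$. The sequence $\alpha_n=f^n(\alpha)$ is a quasi-geodesic of $\Cf$. The \emph{height} $t(c)$ of a curve $c$ is the least integer $n$ minimizing $\df(c,\alpha_n)$. Clearly $t(f(c))=t(c)+1$.

\begin{lemma}\label{lem:height}
There is $C$ such that $|t(c)-t(c')|\leq C\,\df(c,c')$ for all curves, and such that the following holds. If $c=a\cup b$ as in Lemma \ref{lem:twoarcs}, and $\beta,\gamma$ are curves with $\beta\cap a=\gamma\cap b=\varnothing$, then
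\[\min\{t(\beta),t(\gamma)\}-C\leq t(c)\leq\max\{t(\beta),t(\gamma)\}+C.\]
\end{lemma}

\begin{proof}
In a hyperbolic graph, nearest-point projection to a quasi-geodesic is coarsely Lipschitz. This is the first claim. By Lemma \ref{lem:twoarcs} and hyperbolicity, $c$ is uniformly close to a geodesic $[\beta,\gamma]$. It is therefore uniformly close to $[\beta,\alpha_{t(\beta)}]$, to $[\alpha_{t(\gamma)},\gamma]$, or to some $\alpha_n$ with $n$ between $t(\beta)$ and $t(\gamma)$. The function $t$ is constant on the vertices of each of these two geodesics, and $t(\alpha_n)=n$. The second claim follows from the first.
\end{proof}

\begin{definition}[\textbf{Heights}]
For an inessential continuum $K$, set
\[t^-(K)=\inf\{t(c):c\cap K=\varnothing\},\qquad t^+(K)=\sup\{t(c):c\cap K=\varnothing\},\]
where $c$ ranges over all curves. These values may be infinite.
\end{definition}

Heuristically, $t^-(K)$ is finite when $K$ grows in the future, and $t^+(K)$ is finite when it grows in the past.

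\begin{lemma}\label{lem:rules}
Let $K$ and $L$ be inessential continua.
\begin{enumerate}
\item $t^\pm(f(K))=t^\pm(K)+1$.
\item If $K\subset L$, then $t^-(K)\leq t^-(L)\leq t^+(L)\leq t^+(K)$.
\item If $t^-(K)>t^+(L)$, then $K\cap L\neq\varnothing$.
\item For every $A$ there is $\eta>0$ such that $\diam K<\eta$ implies $t^-(K)<-A$ and $t^+(K)>A$.
\item For every $R$ there is $A_R$ such that $\|K\|\leq R$ implies $t^-(K)\leq A_R$ and $t^+(K)\geq-A_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) are immediate. Two disjoint inessential continua lie in a union of at most two disjoint closed disks, so some curve misses both. This gives (3). For (4), take two disjoint curves and apply $f^n$ to both, with $|n|$ large. A small enough set misses one of the two images.

For (5), a set of diameter at most $R$ in $\wt S$ meets a bounded number $m$ of lifts of $\alpha$. It suffices to find a curve that misses $K$ and is within distance $m$ of $\alpha$ (compare \cite[Lemma 4.5]{BHMMW} on the torus). Filling a thin neighbourhood of $K$, we get a polygonal closed disk $D\supset K$ whose lift $\wt D$ meets at most $m$ lifts of $\alpha$. We show that, if it meets any, there is a curve $\alpha'$ disjoint from $\alpha$ such that $\wt D$ meets fewer lifts of $\alpha'$. Repeating this step finishes the proof.

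We may assume that $\alpha$ is transverse to $\partial D$. Among the lifts that meet $\wt D$, choose a line $\ell$ bounding a closed half-plane $H$ that contains none of the others. Then $\wt D\cap H$ meets no lift of $\alpha$ except $\ell$. Let $Y$ be the union of $\ell$ with the translates of $\wt D\cap H$ by the stabilizer of $\ell$. This set is a component of the preimage of its own projection to $S$. A thin equivariant regular neighbourhood of $Y$ therefore has a boundary line $\ell'\subset H$ that projects to a curve $\alpha'$ disjoint from $\alpha$. The line $\ell'$ misses $\wt D$. If a translate of $\wt D$ meets $\ell'$, then by thinness it meets $Y$, and hence it meets $\ell$. So $\wt D$ meets fewer lifts of $\alpha'$ than of $\alpha$.
\end{proof}

\subsection{The uniform bound}
The following lemma is the key step. A long arc can be closed up by a tiny one, and the resulting curve cannot be both very high and very low.

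\begin{lemma}\label{lem:key}
There are $M$ and $N$ such that every connected open set $\wt W\subset\wt S$ with $\diam\wt W>M$ contains a lift of an arc $b\subset S$ with $t^-(b)>-N$ or $t^+(b)<N$.
\end{lemma}

\begin{proof}
Fix an integer $N>C$, and let $\eta$ be given by Lemma \ref{lem:rules}(4) for $A=N$. Cover $S$ by $r$ closed polygonal disks whose lifts have diameter less than $\eta$, and put $M=r\eta$. A connected set that meets at most one lift of each disk has diameter at most $M$. So some polygonal arc in $\wt W$ joins two different lifts of one of these disks, say $B$.

Take a subarc that is minimal for the following property: its endpoints lie in different lifts of $B$, or they project to the same point. If they project to the same point, the subarc projects onto a curve. We split this curve into an arc $a$ of diameter less than $\eta$ and an arc $b$. Otherwise the subarc projects to an arc $b$ that meets $B$ only at its endpoints, and we join these by a polygonal arc $a\subset B$. In both cases $c=a\cup b$ is a curve, $b$ lifts into $\wt W$, and $\diam a<\eta$.

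If $t^-(b)\leq-N$, then each of $a$ and $b$ misses a curve of height at most $-N$. Lemma \ref{lem:height} gives $t(c)\leq C-N<0$. In the same way, $t^+(b)\geq N$ gives $t(c)>0$. The two cannot both hold.
\end{proof}

\begin{proposition}\label{prop:bound}
\begin{enumerate}
\item If $K$ is an inessential continuum with $\|K\|>M$, then $t^-(K)>-N$ or $t^+(K)<N$.
\item If $\wt K\subset\wt S$ is a continuum with $\diam\wt K>M$, then $\diam\wt f^n(\wt K)\to\infty$ as $n\to+\infty$ or as $n\to-\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) fails, $K$ misses a curve of height at most $-N$ and a curve of height at least $N$. So does a connected neighbourhood of $K$, and this contradicts Lemma \ref{lem:key}.

If (2) fails, there are $R$ and $n,m\geq A_R+N$ such that $\wt f^n(\wt K)$ and $\wt f^{-m}(\wt K)$ have diameter less than $R$. The same holds for some connected open neighbourhood $\wt W$ of $\wt K$. Any arc $b$ that lifts into $\wt W$ then has $t^-(b)\leq A_R-n\leq-N$ and $t^+(b)\geq m-A_R\geq N$. This again contradicts Lemma \ref{lem:key}.
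\end{proof}

Item (2) extends \cite[Theorem C]{GT24} to all loxodromic maps.

\section{The essential factor}\label{sec:factor}

\subsection{Monotone quotient}
Given the uniform bound, the quotient is built as in \cite{GT24}.

\begin{proposition}\label{prop:factor}
Let $f$ be loxodromic. The projections of the maximal dynamically bounded continua are the fibres of a monotone semiconjugacy $h$, homotopic to the identity, from $f$ to a homeomorphism $g$ of $S$. The map $g$ is isotopic to $f$, satisfies $\tl(g)=\tl(f)$, and has no nontrivial dynamically bounded continuum.
\end{proposition}

\begin{proof}
Declare two points of $\wt S$ equivalent if they lie in a common dynamically bounded continuum. The classes are connected, and they are permuted by $\wt f$ and by the deck transformations. By Proposition \ref{prop:bound} they have diameter at most $M$. It follows that closures, fillings and limits of classes are dynamically bounded. So the classes are filled continua and form an upper semicontinuous decomposition. A bounded set is not invariant under a nontrivial deck transformation, so each class projects injectively to $S$.

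The quotient of $S$ is thus homeomorphic to $S$, and we choose the identification so that the quotient map $h$ is homotopic to the identity. Let $g$ be the induced homeomorphism. By \eqref{eq:conj}, it is isotopic to $f$ and $\tl(g)=\tl(f)$. If $\wt K$ is dynamically bounded for $g$, then $\wt h^{-1}(\wt K)$ is a dynamically bounded continuum for $f$. It is therefore a single class, and $\wt K$ is a point.
\end{proof}

We call $g$ the \emph{essential factor} of $f$. In the rest of this section and in the next one, heights and the constants $M,N$ refer to the loxodromic map $g$. Every statement has a counterpart for $g^{-1}$, obtained by replacing $t$ with $-t$.

\subsection{Full expansiveness}

\begin{lemma}[\textbf{Dichotomy}]\label{lem:dich}
For every $\delta>0$ there is an integer $N_\delta\geq0$ such that every inessential continuum $K$ with $\diam K\geq\delta$ satisfies $t^-(K)\geq-N_\delta$ or $t^+(K)\leq N_\delta$.
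\end{lemma}

\begin{proof}
There is $n$ such that every such $K$ has $\|g^j(K)\|>M$ for some $|j|\leq n$. Otherwise a limit of suitable lifts would be a nontrivial dynamically bounded continuum. Apply Proposition \ref{prop:bound}(1) to $g^j(K)$, and take $N_\delta=N+n$.
\end{proof}

Write $\dd_n(x,y)=\max_{0\leq j\leq n}\dd(g^j(x),g^j(y))$.

\begin{lemma}\label{lem:stablearc}
For every small $\eps>0$, every $x\in S$ and every $n\geq0$, there is an arc $K\ni x$ contained in $\{y:\dd_n(x,y)\leq\eps\}$ with $t^+(K)\leq N_\eps$.
\end{lemma}

\begin{proof}
Every point lies on a curve within distance $1$ of $\alpha$. Applying this at $g^m(x)$ with $m$ large and pulling back, we find a curve $\beta\ni x$ with $t(\beta)<-N_\eps-n-C$. Follow $\beta$ from $x$ to the first point $y$ with $\dd_n(x,y)=\eps$, and let $K$ be this arc. For some $j\in[0,n]$ we have $\diam g^j(K)\geq\eps$. A parallel copy of $\beta$ misses $K$, so $t^-(g^j(K))<-N_\eps$. By the dichotomy, $t^+(K)\leq t^+(g^j(K))\leq N_\eps$.
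\end{proof}

\begin{proposition}\label{prop:full}
The essential factor $g$ is fully expansive. Moreover, there is $\delta_1>0$ such that every point lies in a stable continuum and in an unstable continuum of diameter at least $\delta_1$.
\end{proposition}

\begin{proof}
We may take $\delta$ small. A continuum of diameter at least $\delta$ then contains an inessential continuum $L$ of diameter at least $\delta/2$. By the dichotomy and symmetry, we may assume that $t^-(L)\geq-N_{\delta/2}$. For $n>N_{\delta/2}+N_\eps$, Lemma \ref{lem:rules}(3) shows that $g^n(L)$ meets every arc given by Lemma \ref{lem:stablearc}. So $g^n(L)$ comes within $\eps$ of every point, and $g$ is fully expansive.

Now fix $x$, take $\eps=e/2$, and let $n\to\infty$ in Lemma \ref{lem:stablearc}. By Lemma \ref{lem:rules}(4), the diameters of the arcs are bounded below, independently of $x$ and $n$. A limit of these arcs is stable by Lemma \ref{lem:kato}(2). The unstable case is symmetric.
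\end{proof}

\section{The essential factor has specification}\label{sec:spec}

\subsection{A rectangle}
One rectangle, located anywhere in $S$, will be enough. Given an embedded square $R=[0,1]^2\subset S$, we call a continuum in $R$ \emph{horizontal} if it meets the left and right sides, and \emph{vertical} if it meets the top and the bottom. The dendrite in the next proof appears, in greater generality, in \cite{Artigue}.

\begin{lemma}\label{lem:rect}
There is an embedded square $R$ in which no horizontal continuum is stable and no vertical continuum is unstable.
\end{lemma}

\begin{proof}
Let $D$ be a closed disk of diameter less than $\min\{\delta_0,\delta_1\}$, which we view in the plane $\wt S$. By Proposition \ref{prop:full} and boundary bumping, every stable or unstable plaque meets $\partial D$. Every open set contains a nontrivial stable continuum, so unstable plaques are nowhere dense. By Baire's theorem, uncountably many of them meet the interior of $D$, and these are nontrivial.

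Collapse each stable plaque to a point. By Moore's theorem the quotient of the plane is a plane. The image $T$ of $D$ is a locally connected continuum. Its complement is connected, and it is dense because each plaque meets $\partial D$. So $T$ contains no Jordan curve, that is, $T$ is a dendrite.

By Lemma \ref{lem:kato}(3), the image in $T$ of a nontrivial unstable plaque contains an arc. Consider the countably many arcs of $T$ that join points of a fixed countable dense set. Every arc of $T$ overlaps one of them along a subarc. Hence the images of two different unstable plaques $U_1,U_2$ have an arc in common. In particular, there are two different stable plaques $S_1,S_2$, each of which meets both $U_1$ and $U_2$.

Choose connected relatively open neighbourhoods $V_i\supset S_i$ and $W_i\supset U_i$ in $D$. Take them so small that no stable plaque meets both $V_1$ and $V_2$, and no unstable plaque meets both $W_1$ and $W_2$. Pick $z_{ij}\in S_i\cap U_j$. Join $z_{i1}$ to $z_{i2}$ by an arc $v_i\subset V_i$, and $z_{1j}$ to $z_{2j}$ by an arc $w_j\subset W_j$. Replace $w_j$ by a subarc from $v_1$ to $v_2$ whose interior misses both. Then replace $v_i$ by its subarc between $w_1$ and $w_2$. The four arcs form a Jordan curve, which bounds a square $R\subset D$ with left and right sides $v_1,v_2$. This square has the required property.
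\end{proof}

\begin{lemma}\label{lem:cross}
There is an integer $N_R\geq0$ such that every horizontal arc $\gamma$ has $t^-(\gamma)\geq-N_R$, and every arc $J\subset S$ with $t^-(J)>N_R$ has a horizontal subarc.
\end{lemma}

\begin{proof}
Suppose that $t^-(\gamma_i)\to-\infty$ for horizontal arcs $\gamma_i$. Fix $j>N_e-t^+(R)$. Then $t^+(g^j(\gamma_i))>N_e$, and $t^-(g^j(\gamma_i))<-N_e$ for large $i$. By the dichotomy, $\diam g^j(\gamma_i)<e$ for large $i$. So a limit of the $\gamma_i$ is a stable horizontal continuum, contrary to Lemma \ref{lem:rect}.

This proves the first claim. By symmetry, we can also ask that $t^+\leq N_R$ on vertical arcs. Then $J$ meets every vertical arc, by Lemma \ref{lem:rules}(3). The crossing lemma gives a horizontal continuum in $J\cap R$, and this is a subarc of $J$.
\end{proof}

\subsection{Connected shadowing}
Let $Q(x,n,\eps)$ be the component of $x$ in the open set $\{y:\dd_n(x,y)<\eps\}$. We prove a refinement of periodic specification, which we will need in Section \ref{sec:example}. The fixed point argument at the end of the proof is that of Papini and Zanolin \cite{PZ}.

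\begin{proposition}\label{prop:spec}
For every $\eps>0$ there is an integer $G(\eps)\geq1$ with the following property. Consider triples $(x_i,n_i,\eps_i)$ for $1\leq i\leq r$, put $\eps_{r+1}=\eps_1$, and let $s_1<\dots<s_{r+1}=s_1+p$ be times with
\[s_{i+1}-s_i-n_i\geq G(\eps_i)+G(\eps_{i+1}).\]
Then there is $y=g^p(y)$ with $g^{s_i}(y)\in Q(x_i,n_i,\eps_i)$ for $1\leq i\leq r$.
\end{proposition}

\begin{proof}
We may take $\eps$ small. Put $\delta=\eps/4$ and $G(\eps)=N_R+N_\delta+1$. Let $Q^*(x,n,\eps)$ be the component of $x$ in $\{y:\dd_n(x,y)\leq\eps/2\}$. It is a compact subset of $Q(x,n,\eps)$.

\smallskip
\noindent\textbf{Step 1. One segment.} Let $a,b\geq G(\eps)$. We claim that every horizontal arc $\gamma$ has a subarc $\gamma'$ such that $g^a(\gamma')\subset Q^*(x,n,\eps)$ and $g^{a+n+b}(\gamma')$ is horizontal.

We have $t^-(g^a(\gamma))>N_\delta$. So $g^a(\gamma)$ meets the arc $K$ that Lemma \ref{lem:stablearc} gives for $x$, $n$ and $\delta$, at some point $z$. If $\dd_n(z,\cdot)\leq\delta$ on all of $g^a(\gamma)$, put $J=g^a(\gamma)$. Then $t^-(g^n(J))\geq-N_\delta$.

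Otherwise, let $J$ be a subarc of $g^a(\gamma)$ running from $z$ to the first point where $\dd_n(z,\cdot)=\delta$. Then $\diam g^j(J)\geq\delta$ for some $j\in[0,n]$. By Lemma \ref{lem:rules}(2),
\[t^+(g^j(J))\geq t^-(g^{a+j}(\gamma))>N_\delta.\]
The dichotomy gives $t^-(g^j(J))\geq-N_\delta$, and so again $t^-(g^n(J))\geq-N_\delta$.

In both cases $K\cup J\subset Q^*(x,n,\eps)$ and $t^-(g^{n+b}(J))>N_R$. The claim follows from Lemma \ref{lem:cross}.

\smallskip
\noindent\textbf{Step 2. Closing the orbit.} After shifting time, assume that $s_1=G(\eps_1)$. Let $H$ be the compact set of points $y\in R$ such that $g^p(y)\in R$ and $g^{s_i}(y)\in Q^*(x_i,n_i,\eps_i)$ for $1\leq i\leq r$. Applying Step 1 to each segment in turn, we see that every horizontal arc has a subarc in $H$ whose image by $g^p$ is horizontal.

Let $u,v$ be the horizontal and vertical coordinates on $R$. Along such a subarc, the function $u\circ g^p-u$ takes a nonpositive value and a nonnegative value. So $\{y\in H:u(g^p(y))=u(y)\}$ meets every horizontal arc, and by the crossing lemma it contains a vertical continuum. On that continuum, $v\circ g^p-v$ is nonnegative at the bottom and nonpositive at the top. It therefore vanishes at some point, which is the required fixed point of $g^p$.
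\end{proof}

\section{Fully expansive homeomorphisms are loxodromic}\label{sec:converse}

In this section $g$ is any fully expansive homeomorphism of $S$, and $\delta_0$ is given by Lemma \ref{lem:kato}.

\begin{lemma}\label{lem:meet}
There are $\eps>0$ and $n_0$ with the following property. Let $K,L$ be arcs of diameter at most $\delta_0$, and let $a,b\geq n_0$. If $g^a(K)$ and $g^{-b}(L)$ are both $\eps$-dense, then they intersect.
\end{lemma}

\begin{proof}
Otherwise there are disjoint arcs $A_i=g^{a_i}(K_i)$ and $B_i=g^{-b_i}(L_i)$ that converge to $S$, with $a_i,b_i\to\infty$ and $\diam K_i,\diam L_i\leq\delta_0$. By Lemma \ref{lem:kato}, a limit of subarcs of the $A_i$ of diameter at most $\delta_0$ is unstable, and such a limit for the $B_i$ is stable. In particular, every open set contains a nontrivial stable continuum. So unstable continua are nowhere dense.

Let $D$ be a closed metric disk of radius $3r$, with $6r\leq\delta_0$, and write $|z|$ for the distance to its centre. Fix $m\geq2$. Choose $m$ points with $|z|<r$ that lie in different unstable plaques of $D$. For large $i$, the arc $A_i$ passes near each of these points, and we follow it from there until it reaches $\partial D$. These $m$ subarcs accumulate only on the corresponding plaques. Hence, for large $i$, their mutual distances exceed some $\rho>0$ that does not depend on $i$.

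From them we extract $m$ arcs crossing the annulus $\{r\leq|z|\leq3r\}$. They cut it into $m$ sectors. One sector $\Sigma$, bounded by two arcs $A',A''\subset A_i$, has area at most $\operatorname{area}(D)/m$. The circle $\{|z|=2r\}$ crosses $\Sigma$ from $A'$ to $A''$, so it has a point in $\Sigma$ at distance at least $\rho/2$ from both. If $i=i(m)\geq m$ is large enough, $B_i$ enters $\Sigma$ within $r/4$ of this point. Since $B_i$ misses $A'\cup A''$, it has a subarc
\[B'\subset\Sigma\cap\{3r/2\leq|z|\leq5r/2\},\qquad\diam B'\geq r/4.\]
By the area bound, every point of $B'$ is within $O(m^{-1/2})$ of $A'\cup A''$.

Let $m\to\infty$ along a subsequence. We obtain a nontrivial stable continuum contained in the union of two unstable continua. Either it lies in the first one, or it has a nontrivial subcontinuum that misses the first and so lies in the second. Both cases contradict Lemma \ref{lem:kato}(3).
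\end{proof}

The next argument is modelled on the nesting argument of Masur and Minsky \cite{MM}.

\begin{proposition}\label{prop:converse}
Every fully expansive homeomorphism $g$ of $S$ is loxodromic.
\end{proposition}

\begin{proof}
Decrease the constant $\eps$ of Lemma \ref{lem:meet} so that $\eps$-dense sets have diameter greater than $\delta_0$. A \emph{test arc} is an arc with diameter in $[\delta_0/2,\delta_0]$. There is $n_1\geq n_0$ such that each test arc is \emph{forward}, meaning that its images by $g^n$ are $\eps$-dense for all $n\geq n_1$, or \emph{backward}, meaning the same for $g^{-n}$. Put $q=2n_1$. By Lemma \ref{lem:meet},
\begin{equation}\label{eq:meet}
g^n(K)\cap L\neq\varnothing\quad\text{if $K$ is forward, $L$ is backward and $n\geq q$.}
\end{equation}

Both types occur. Indeed, suppose that all test arcs are forward. If $J$ is an arc of diameter at most $\delta_0$, then $g^{-n}(J)$ contains no test arc for $n\geq n_1$, so $J$ is unstable. A curve is a finite union of such arcs, so it would be unstable too. This is impossible for a non-contractible curve. The other case is symmetric.

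Call a curve forward if it contains a forward test arc. If $c$ is forward and $c'$ is adjacent to $c$, then $g^q(c')$ is forward. To see this, note that $g^q(c')$ meets $g^q(c)$ in at most one point. So it contains a test arc disjoint from $g^q(c)$, and by \eqref{eq:meet} this arc is not backward.

Fix a forward curve $c$, a backward test arc $L$, and a curve $c^*$ that misses $L$. Let $r=\df(c,g^{-n}(c^*))$. By induction along a geodesic, $g^{qr-n}(c^*)$ is forward. Its image by $g^{n-qr}$ misses $L$, so \eqref{eq:meet} forces $n-qr<q$. Hence $\tl(g)\geq1/q$.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proofs}

\subsection{The conservative model}
We quote two results. The first is due to Burguet \cite{Burguet}; we use the form given in \cite[Theorem 1.5]{CM}. If a homeomorphism of a compact metric space has specification, then every aperiodic ergodic automorphism of smaller entropy is realized by one of its fully supported invariant probability measures. The second is the Oxtoby--Ulam theorem \cite{OU}. Every atomless fully supported probability measure on $S$ is sent to normalized area by a homeomorphism isotopic to the identity.

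\begin{proof}[Proof of Theorem \ref{thmB}]
Item (1) and the description of the fibres come from Propositions \ref{prop:factor} and \ref{prop:full}. Proposition \ref{prop:spec} gives periodic specification. Shadowing arbitrary sequences of two distinct points gives positive entropy. Item (4) follows from the two results just quoted.

It remains to prove uniqueness. Let $h'$ be a monotone semiconjugacy from $f$ to a fully expansive homeomorphism $g'$ of $S$. We may assume that $h'$ is homotopic to the identity. The map $g'$ is loxodromic, so it has its own essential factor. A nontrivial fibre of that quotient would have iterates converging to $S$. These iterates are fibres too, so the quotient map would be constant, which is false. Hence $g'$ has no nontrivial dynamically bounded continuum.

The lift $\wt h'$ is monotone and at bounded distance from the identity. So its fibres are dynamically bounded continua for $f$. It also sends each dynamically bounded continuum to a dynamically bounded continuum for $g'$, that is, to a point. Thus $h'$ and $h$ have the same fibres.
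\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
A map with such a rotation set is loxodromic \cite[Theorem 1.3]{BHMMW}. The semiconjugacy and the change of coordinates in Theorem \ref{thmB} both lift to maps at bounded distance from the identity. So they preserve the rotation set.
\end{proof}

\subsection{The pseudo-Anosov class}
The first step below follows the approximation argument of \cite{FHL}.

\begin{proposition}\label{prop:pA}
An orientation-preserving loxodromic homeomorphism $f$ is isotopic to a pseudo-Anosov map relative to a single periodic orbit.
\end{proposition}

\begin{proof}
Let $g$ be the essential factor of $f$, with semiconjugacy $h$.

\smallskip
\noindent\textbf{Step 1. Dense invariant sets.} We claim that if $g'$ is close enough to $g$, and $P$ is a sufficiently dense finite $g'$-invariant set, then $g'$ is loxodromic for $d_P$.

By uniform hyperbolicity there is $\Delta$, independent of $P$, such that an isometry $\phi$ is loxodromic whenever $d_P(c,\phi^2c)>d_P(c,\phi c)+\Delta$ for some $c$. Since $\tl(g)>0$, there is $m$ with
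\[\df(\alpha,g^{2m}(\alpha))>\df(\alpha,g^m(\alpha))+\Delta+4.\]
For $i=1,2$, choose a polygonal curve $\beta_i$ that is disjoint from $g^{im}(\alpha)$ and transverse to $\alpha$. If $P$ is dense enough, it meets each complementary component of $\alpha\cup\beta_1\cup\beta_2$. This remains true after a small isotopy that moves the three curves off $P$, giving curves $\alpha',\beta_1',\beta_2'$. Then $d_P(\alpha',\beta_i')=\df(\alpha,\beta_i)$. If $g'$ is close to $g$, then $(g')^{im}(\alpha')$ misses $\beta_i'$. So $d_P(\alpha',(g')^{im}(\alpha'))$ differs from $\df(\alpha,g^{im}(\alpha))$ by at most $2$, and the claim follows.

\smallskip
\noindent\textbf{Step 2. An orbit of prime period.} By periodic specification, $g$ has an arbitrarily dense periodic orbit of prime period $p$. The fibre of $h$ over one of its points is invariant under $f^p$, and it lifts to a filled continuum of the plane. By the Cartwright--Littlewood theorem \cite{CL}, it contains a fixed point of $f^p$. Let $O$ be the $f$-orbit of this point. It has period $p$.

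With $h_i$ as in \eqref{eq:conj} and $i$ large, Step 1 applies to $g'=h_ifh_i^{-1}$ and $P=h_i(O)$. So $f$ is loxodromic for $d_O$. In particular,
\begin{equation}\label{eq:nocurve}
\text{no non-contractible curve has a periodic isotopy class relative to $O$.}
\end{equation}

\smallskip
\noindent\textbf{Step 3. Reducing disks.} We use the Nielsen--Thurston classification \cite{FM}. By \eqref{eq:nocurve}, the class of $f$ relative to $O$ is not periodic. If it is pseudo-Anosov, we are done. Otherwise, each reducing curve bounds a disk in $S$ containing at least two points of $O$. The outermost such disks split $O$ into blocks of equal size. As $p$ is prime, there is only one block. So $f$ is isotopic relative to $O$ to a map $f_1$ that preserves a closed disk $B\supset O$.

Modify $f_1$ inside $B$ to a map $f_2$ that fixes an interior point $z_2$ of $B$. The class of $f_2$ relative to $z_2$ is pseudo-Anosov. If it were not, some non-contractible curve would have a periodic class relative to $z_2$. We could take this curve outside $B$, contradicting \eqref{eq:nocurve}.

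Choose a lift of $f_1$ that preserves a lift $\wt B$ of $B$, and let $\wt f$ and $\wt f_2$ be the lifts obtained from it through the isotopies. The map $\wt f$ permutes the $p$ lifts of points of $O$ in $\wt B$. By Brouwer's theorem, it has a fixed point $\wt z$. The map $\wt f_2$ fixes the lift $\wt z_2\in\wt B$ of $z_2$, and it induces the same automorphism of the deck group as $\wt f$. Conjugate $f_2$ by a map isotopic to the identity whose natural lift sends $\wt z_2$ to $\wt z$. The result induces the same automorphism of $\pi_1(S,z)$ as $f$, so it is isotopic to $f$ relative to $z$ \cite{FM}. Hence $f$ is pseudo-Anosov relative to the fixed point $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Theorem \ref{thmB} shows that (1) implies (2). The converse follows from Proposition \ref{prop:converse}, since monotone semiconjugacies preserve $\tl$. Proposition \ref{prop:pA} shows that (1) implies (4), which contains (3). Finally, (3) implies (1) by \cite{MM} and \cite[Lemma 4.2]{BHW}.
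\end{proof}

\section{Proof of Theorem D}\label{sec:example}

We start from a map whose periodic points lie in a totally disconnected compact set $X$. We conjugate it repeatedly by homeomorphisms supported off $X$, so as to drag longer and longer orbit segments into prescribed places. The scheme is in the spirit of the Anosov--Katok and Denjoy--Rees constructions \cite{AK,BCL}, and ergodicity is obtained as in \cite{GIKN}.

\subsection{The initial map}

\begin{lemma}\label{lem:initial}
The given isotopy class contains a loxodromic map $f$, with a monotone semiconjugacy $h$ onto an essential factor $g$, and compact invariant sets $E\subset X$, such that:
\begin{enumerate}
\item $X$ is totally disconnected and contains every periodic point of $f$;
\item $E$ is finite and $h^{-1}(h(E))=E$;
\item the points whose forward and backward orbits both converge to $E$ are dense.
\end{enumerate}
\end{lemma}

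\begin{proof}
Axiom A diffeomorphisms with totally disconnected nonwandering set are $\mathcal C^0$-dense \cite{SS}, and being loxodromic is an open condition. So the class contains a loxodromic diffeomorphism $f_0$ of this kind, with nonwandering set $\Omega$. Its attractors and repellers are finitely many periodic sinks and sources. The basins of the sinks form a dense open set, and so do those of the sources.

Let $g$ be the essential factor of $f_0$. Collapse to a point each of the finitely many fibres that contain a sink or a source. We obtain a homeomorphism $f$ of $S$, which is loxodromic and isotopic to $f_0$ by \eqref{eq:conj}, and which still factors monotonically onto $g$. Let $E$ be the set of collapsed points, and let $X$ be the image of $\Omega$. A nontrivial continuum in $X$ would have a nontrivial subcontinuum missing $E$, and this would be the homeomorphic image of a continuum in $\Omega$. So $X$ is totally disconnected. The other properties are clear.
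\end{proof}

Put $V=S\setminus X$. This set is open and dense, and $W\cap V$ is connected for every connected open set $W$.

\subsection{Towers and moves}
For $x\in V$, $T\geq1$ and $\eta>0$, the set $W=h^{-1}(Q(h(x),T,\eta))$ is open and connected. We call $(x,T,\eta)$ a \emph{tower} with \emph{base} $W$ if its \emph{levels} $W,f(W),\dots,f^T(W)$ are pairwise disjoint and their closures miss $E$. Its \emph{ends} are $W$ and $f^T(W)$.

Let $\kappa$ be isotopic to the identity with compact support in $W\cap V$. The associated \emph{move} $k$ equals $f^j\kappa f^{-j}$ on $f^j(W)$ for $1\leq j\leq T$, and is the identity elsewhere. It fixes $X$ pointwise, and a direct computation gives
\begin{equation}\label{eq:move}
kfk^{-1}=f\psi,
\end{equation}
where $\psi$ equals $\kappa$ on $W$, equals $k^{-1}$ on $f^T(W)$, and is the identity elsewhere. Since $W\cap V$ is connected, $\kappa$ can be chosen to send any finite list of distinct points of $W\cap V$ to any other list of as many distinct points.

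Suppose that the orbit of $u\in V$ converges to $E$ in both directions. By Lemma \ref{lem:initial}(2), $h(u)$ is not periodic, and preimages of small neighbourhoods of $h(E)$ are small neighbourhoods of $E$. So for $l$ large and then $\eta$ small, $(f^{-l}(u),2l,\eta)$ is a tower whose ends are as close to $E$ as we wish. We call it a \emph{thin tower through $u$}.

\subsection{The induction}
Let $(U_n)_{n\geq1}$ be a basis of nonempty open sets. We construct towers $\mathcal T_1,\mathcal T_1',\mathcal T_2,\mathcal T_2',\dots$, with moves $k_1,k_1',k_2,k_2',\dots$, subject to the following rule.
\begin{itemize}
\item[($\star$)] The ends of each tower miss the levels of all earlier towers, and the ends of $\mathcal T_n$ and $\mathcal T_n'$ lie within $2^{-n}$ of $E$.
\end{itemize}
Write $\mathcal T_n=(x_n,T_n,\eta_n)$, with base $W_n$. Put $\Phi_0=\mathrm{id}$, $\Phi_n=\Phi_{n-1}k_nk_n'$ and $f_n=\Phi_nf\Phi_n^{-1}$. Then
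\[\sigma_n=\bigl(\Phi_{n-1}(f^j(x_n))\bigr)_{1\leq j\leq T_n}\]
is an orbit segment of $f_{n-1}$. We shall arrange the following, where $\eps_n>0$ may be taken as small as we like at stage $n$.
\begin{enumerate}
\item[(a)] $\sigma_{n+1}$ contains disjoint blocks of length $T_n$, each within $\eps_n$ of $\sigma_n$ term by term. For $n\geq2$, they fill a proportion at least $1-2^{-n}$ of $\sigma_{n+1}$.
\item[(b)] Some term of $\sigma_{n+1}$ lies in $U_n$.
\item[(c)] $G(\eta_{n+1})\leq2^{-n-3}T_{n+1}$, where $G$ comes from Proposition \ref{prop:spec}.
\end{enumerate}
Let $\mathcal T_1$ be a thin tower satisfying ($\star$). Suppose that $\mathcal T_n$ and $\Phi_{n-1}$ have been defined.

\smallskip
\noindent\textbf{Step 1. A long orbit.} Let $\mathcal T_n'=(f^{-l}(u),2l,\eta')$ be a thin tower satisfying ($\star$), through a point $u\in\Phi_{n-1}^{-1}(U_n)\cap V$. Call its base $W'$. Choose $\zeta>0$ so small that the preimage by $h$ of the $2\zeta$-neighbourhood of $h(E)$ lies within $2^{-n-1}$ of $E$ and misses the levels of all towers built so far.

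The set $h(\overline{W_n})$ is compact and misses the invariant set $h(E)$. So there is $\rho\in(0,\zeta)$ such that its first $T_n+2G(\eta_n)+G(\zeta)$ iterates stay at distance at least $\rho$ from $h(E)$.

Given $m\geq1$, apply Proposition \ref{prop:spec} with the shortest allowed gaps. The resulting conditions are open and $V$ is dense, so we obtain a point $y\in V$ with this itinerary:
\begin{itemize}
\item at time $0$, the point $h(y)$ is within $\rho/2$ of $h(E)$;
\item at a time $s'$, the orbit of $y$ is in $W'$;
\item at times $s_1<\dots<s_m$, with $s_1>s'+2l$ and $s_{i+1}-s_i=T_n+2G(\eta_n)$, it is in $W_n$;
\item at time $T=s_m+T_n+G(\eta_n)+G(\zeta)$, the point $g^T(h(y))$ is within $\zeta$ of $h(E)$.
\end{itemize}
The times $s'$ and $s_1$ do not depend on $m$. By the choice of $\rho$,
\begin{equation}\label{eq:away}
\dd\bigl(g^s(h(y)),h(E)\bigr)\geq\rho\quad\text{for }s_1\leq s\leq T.
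\end{equation}

\smallskip
\noindent\textbf{Step 2. The next tower.} We now choose its precision independently of $m$. Let $Y$ be the compact set of points $z$ with $\dd(z,h(E))\leq\rho/2$ and $\dd(g^s(z),h(E))\geq\rho$ for $s_1\leq s\leq2s_1$. It contains no periodic point of period at most $s_1$. So there is $\eta_{n+1}\in(0,\rho/4)$ such that $\dd(g^s(z),z)>2\eta_{n+1}$ for all $z\in Y$ and $1\leq s\leq s_1$.

Take $m$ so large that $T\geq2s_1$, that $G(\eta_{n+1})\leq2^{-n-3}T$ and, if $n\geq2$, that $mT_n\geq(1-2^{-n})T$. The last condition can be met thanks to (c) at the previous stage. Put $x_{n+1}=y$ and $T_{n+1}=T$.

We have $h(y)\in Y$. Together with \eqref{eq:away}, this gives $\dd(g^s(h(y)),h(y))>2\eta_{n+1}$ for $1\leq s\leq T$. So the levels of $\mathcal T_{n+1}=(x_{n+1},T_{n+1},\eta_{n+1})$ are pairwise disjoint. By \eqref{eq:away}, the closure of the last level misses $E$, and by invariance so do the closures of the others. The choice of $\zeta$ gives ($\star$).

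\smallskip
\noindent\textbf{Step 3. The moves.} The points $f^s(y)$ are distinct, because $y\in V$. Choose $w\in W'\cap V$ outside the orbit of $y$, with $f^l(w)\in\Phi_{n-1}^{-1}(U_n)$. Define $k_n'$ by a map $\kappa'$ that sends $f^{s'}(y)$ to $w$ and fixes all other points $f^s(y)$ with $0\leq s\leq T$. Define $k_n$ by a map $\kappa$ that sends the $m$ points $f^{s_i}(y)$ to distinct points very close to $x_n$, and fixes the points $f^{l-j}(w)$ for $1\leq j\leq T_n$. Then
\[\Phi_n(f^{s'+l}(y))=\Phi_{n-1}(f^l(w))\in U_n,\qquad
\Phi_n(f^{s_i+j}(y))=\Phi_{n-1}\bigl(f^j(\kappa(f^{s_i}(y)))\bigr)\]
for $1\leq j\leq T_n$. This gives (b) and (a), and completes the induction.

\smallskip
We specify the $\eps_n$ as follows. At stage $i$, choose $r_i\leq1$ such that the ball of radius $2r_i$ around the term given by (b) lies in $U_i$. At each later stage $n$, require $\eps_n\leq2^{-n}r_i$.

\subsection{The limit}
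\begin{proof}[Proof of Theorem \ref{thmD}]
By ($\star$), the map $\psi$ that \eqref{eq:move} associates with a move commutes with all earlier moves. So $f_n=f\psi_1\psi_1'\cdots\psi_n\psi_n'$. These maps are supported in the ends of the towers, which are pairwise disjoint connected sets shrinking to the finite set $E$. Hence $f_n$ converges uniformly to a homeomorphism $F$ that preserves $E$ and agrees with $f_n$ outside the $2^{-n}$-neighbourhood of $E$. As a limit of conjugates of $f$ by maps isotopic to the identity, $F$ is loxodromic and isotopic to $f$.

A periodic orbit of $F$ outside $E$ is a periodic orbit of $f_n$ for large $n$. It therefore lies in $\Phi_n(X)=X$. So all periodic points of $F$ lie in $X$.

Let $\mu_n$ be the empirical measure of $\sigma_n$. For $n'>n\geq2$, property (a) shows that a proportion at least $1-2^{1-n}$ of $\sigma_{n'}$ is filled by blocks within $\sum_{i\geq n}\eps_i$ of $\sigma_n$. It follows that $\mu_n$ converges to a probability measure $\mu$. This measure is $F$-invariant, because $f_n\to F$ and $T_n\to\infty$. By (b) and the choice of the $\eps_n$, a fixed closed ball in $U_i$ has $\mu_{n'}$-measure at least $1/(2T_{i+1})$ for all large $n'$. So $\mu$ has full support.

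To prove ergodicity, let $\varphi$ be continuous with $|\varphi|\leq1$, let $\bar\varphi=\int\varphi\,d\mu$, and fix $\eps>0$. Choose $n$ with $2^{1-n}<\eps$ and so large that the average of $\varphi$ on each of the above blocks is within $\eps$ of $\bar\varphi$. Take $L>T_n/\eps$. In a window of $L$ consecutive terms of $\sigma_{n'}$, at most two blocks are cut. So the average of $\varphi$ on the window differs from $\bar\varphi$ by at most $5\eps$ plus twice the proportion of its terms lying in no block. Averaging over the windows and letting $n'\to\infty$ gives
\[\int\Bigl|\frac1L\sum_{j=0}^{L-1}\varphi\circ F^j-\bar\varphi\Bigr|\,d\mu\leq7\eps.\]
Hence the Birkhoff averages of $\varphi$ converge to $\bar\varphi$ in $L^1(\mu)$, and $\mu$ is ergodic.

An ergodic measure of full support on $S$ has no atoms. By the Oxtoby--Ulam theorem, a conjugate of $F$ in the same isotopy class is area preserving and ergodic, and its periodic points lie in a homeomorphic copy of $X$. Finally, the identity class of $\T^2$ contains loxodromic maps, and these are exactly the maps whose rotation set has nonempty interior \cite[Theorem 1.3]{BHMMW}.
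\end{proof}

\end{document}
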